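\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ddc}{dd^c}
\newcommand{\dc}{d^c}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{\bf Sharp diameter estimates for K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly which Orlicz bounds on the volume density force a uniform
diameter bound and uniform local non-collapsing for K\"ahler metrics, smooth or
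singular. For densities in $L\log^nL(\log\log L)^q$ the condition is $q>2n-1$.
We also obtain the optimal non-collapsing rate for $L^p$ densities, and a uniform
Poincar\'e inequality for densities in the critical space $L\log^nL$.
\end{abstract}

\noindent
\textbf{\textit{Keywords:}} Diameter, Non-collapsing, Closed positive current,
Monge-Amp\`ere equation, Gromov-Hausdorff topology.

\medskip
\noindent
\textbf{\textit{Mathematics Subject Classification 2020:}} 32U15, 32Q15, 32W20, 53C23.

\section{Introduction}

Throughout the paper $X$ is a connected compact complex manifold of dimension
$n\ge1$ with a fixed K\"ahler form $\omega_X$, and $\nu$ is the probability
measure proportional to $\omega_X^n$. Degenerating families of K\"ahler metrics,
such as those produced by the K\"ahler-Ricci flow, often come with good control
of the volume form and no lower bound on the Ricci curvature. One would therefore
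like to know how much integrability of the volume density is needed to bound the
diameter and the volumes of small balls, and thereby to extract Gromov-Hausdorff
limits. We give a necessary and sufficient condition.

Denote by $\mathcal S(X)$ the set of closed positive $(1,1)$-currents $\omega$ on
$X$ which restrict to a smooth K\"ahler form on some non-empty Zariski open set
$U_\omega$. Nothing is assumed about the potentials of $\omega$ near
$X\setminus U_\omega$. The volume $V_\omega:=\int_{U_\omega}\omega^n$ is finite
(see \cite{BEGZ}), and we write
$$\mu_\omega:=V_\omega^{-1}\one_{U_\omega}\omega^n=f_\omega\,\nu .$$
Let $(\widehat X,\omega)$ be the metric completion of $(U_\omega,\omega)$, with
distance $d_\omega$ and open balls $B_\omega(x,r)$. We also regard $\mu_\omega$
as a probability measure on $\widehat X$ carried by $U_\omega$. By a
\emph{weight} we mean any non-decreasing function
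$\Phi:[0,\infty)\to[1,\infty)$. Given a weight and constants $A,K>0$, put
$$\mathcal N_\Phi(\omega):=\int_X f_\omega\,\Phi(\log^+f_\omega)\,d\nu,\qquad
\mathcal S(X,A):=\big\{\omega\in\mathcal S(X):\{\omega\}\cdot\{\omega_X\}^{n-1}\le A\big\},$$
$$\mathcal V(X,A,\Phi,K):=\big\{\omega\in\mathcal S(X,A):\mathcal N_\Phi(\omega)\le K\big\}.$$
The volume $V_\omega$ is allowed to tend to $0$ within these families.

Most of the literature deals with the Nash entropy, that is, with
$\Phi(t)=(1+t)^p$ for $p>n$. For this weight Guo-Phong-Song-Sturm
\cite{GPSS1,GPSS2} proved uniform diameter, non-collapsing and Sobolev estimates
under an additional lower bound on $f_\omega$. The lower bound was removed by Vu
\cite{Vu}, Guedj-T\^o \cite{GT} and Guo-Phong-Song-Sturm \cite{GPSS3}. The result
of Vu \cite[Theorem 1.1]{Vu}, which is our starting point, covers the currents in
$\mathcal V(X,A,\Phi,K)$ having bounded potentials and semi-positive class.
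Nguyen-Vu \cite{NV} extended it to big classes. For smooth metrics, W.~Zhang and
Y.~Zhang \cite{ZZ2} recently obtained the optimal Sobolev and non-collapsing
exponents.

Less is known for weights close to $t^n$. For
\begin{equation}\label{eq-loglog}
\Phi(t)=(1+t)^n\log^q(e+t),
\end{equation}
Guedj-Guenancia-Zeriahi \cite[Theorem B]{GGZ} bounded the diameter of smooth
metrics when $q>2n$ and the class stays in a compact subset of the K\"ahler cone.
They also gave radial examples showing that this is not far from optimal. The
best result we know of is due to L.~Zhang and Z.~Zhang \cite{LZZ} (see also
\cite{Liu}). It gives diameter and non-collapsing estimates for smooth metrics in
degenerating classes when, for large $t$,
$$\Phi(t)\ge t^n(\log t)^{2n}\cdots(\log_{k-1}t)^{2n}(\log_kt)^{q},\qquad q>2n,$$
where $k\ge1$ and $\log_k$ is the $k$-fold iterated logarithm. Our first theorem
identifies the exact threshold, which turns out to be lower.

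\begin{theorem}\label{th-main}
For a weight $\Phi$, the following statements are equivalent.

(i) One has
\begin{equation}\label{eq-criterion}
\int_1^\infty\Big(\frac{t^n}{\Phi(t)}\Big)^{\frac1{2n-1}}\,\frac{dt}{t}<\infty .
\end{equation}

(ii) For all $A,K>0$ there are a constant $C$ and a function
$\kappa:(0,\infty)\to(0,1]$ such that
$$\diam(\widehat X,\omega)\le C,\qquad \mu_\omega(B_\omega(x,r))\ge\kappa(r)$$
for all $\omega\in\mathcal V(X,A,\Phi,K)$, $x\in\widehat X$ and $r>0$.

(iii) For all $A,K>0$ the spaces $(\widehat X,\omega)$ with
$\omega\in\mathcal V(X,A,\Phi,K)$ are compact and form a relatively compact set
in the Gromov-Hausdorff topology.

(iv) For every $K>0$ the smooth K\"ahler forms $\omega\in\{\omega_X\}$ with
$\mathcal N_\Phi(\omega)\le K$ have uniformly bounded diameter.
\end{theorem}

Thus, for the weight \eqref{eq-loglog} and on every $X$, the uniform estimates
hold when $q>2n-1$ and fail when $q\le 2n-1$. The positive part of Theorem
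\ref{th-main} follows from an explicit inequality in which no weight appears. For
$0<m\le1$ set
$$\mathcal R_\omega(m):=m^{\frac1{2n}}\sqrt{\log(e/m)}
+\int_0^\infty\min\big\{m,\ \mu_\omega(f_\omega>e^{t^2})\big\}^{\frac1{2n}}\,dt .$$

\begin{theorem}\label{th-lorentz}
There is a constant $C$, depending only on $(X,\omega_X)$, such that
$$\diam(\widehat X,\omega)\le C\sqrt A\;\mathcal R_\omega(1),\qquad
r\le C\sqrt A\;\mathcal R_\omega\big(\mu_\omega(B_\omega(x,r))\big)$$
for all $A>0$, $\omega\in\mathcal S(X,A)$, $x\in\widehat X$ and all real numbers
$0<r\le\diam(\widehat X,\omega)$.
\end{theorem}

In other words, the diameter is controlled linearly by the norm of
$(\log^+f_\omega)^{1/2}$ in the Lorentz space $L^{2n,1}(\mu_\omega)$. The second
inequality gives optimal rates under the two most common hypotheses.

\begin{corollary}\label{cor-rates}
Let $\omega\in\mathcal S(X,A)$, $x\in\widehat X$ and $0<r\le1/2$. The following
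estimates hold with $c>0$ depending only on $X,\omega_X,A,p,K$.

(i) If $p>n$ and $\mu_\omega(f_\omega>e^t)\le Kt^{-p}$ for all $t>0$, then
$\mu_\omega(B_\omega(x,r))\ge c\,r^{\frac{2np}{p-n}}$.

(ii) If $p>1$ and $\|f_\omega\|_{L^p(\nu)}\le K$, then
$$\mu_\omega(B_\omega(x,r))\ge c\,\frac{r^{2n}}{|\log r|^{n}} .$$
\end{corollary}

For smooth metrics of bounded Nash entropy, (i) is due to \cite{ZZ2}, and the
exponent is optimal by \cite[Example 3.1]{GS}. Here we allow singular metrics and
need only a weak-type bound. Part (ii) improves the rate
$r^{2n}|\log r|^{-2n-\delta}$, $\delta>0$, of \cite{ZZ1}; see also \cite{LZZ}.
Example \ref{ex-log} shows that the power $n$ of the logarithm is optimal, even
for smooth metrics in $\{\omega_X\}$ with uniformly bounded densities. If $K_X$
is nef, then the classes and the densities stay bounded along the normalized
K\"ahler-Ricci flow (see the proof of \cite[Theorem 1.3]{Vu}), so (ii) holds
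along the flow uniformly in time.

These results are deduced from an estimate which involves neither $\omega_X$ nor
$f_\omega$. Let $\theta$ be any smooth closed real $(1,1)$-form in $\{\omega\}$,
and let $\mathcal P_\theta$ be the set of $\theta$-psh functions $v$ with
$\sup_Xv=0$. Write $\omega=\theta+\ddc\varphi$ with
$\varphi\in\mathcal P_\theta$. For a Borel set $E\subset X$ define
$$\Lambda_E(t):=\sup_{v\in\mathcal P_\theta}\mu_\omega\big(E\cap\{v\le-t\}\big),\qquad
I_E(m):=\int_0^\infty\min\{m,\Lambda_E(t^2)\}^{\frac1{2n}}\,dt .$$

\begin{theorem}\label{th-dim}
There is a constant $C_n$, depending only on $n$, with the following property.
Let $\omega\in\mathcal S(X)$, $x\in\widehat X$ and $r>0$. Put
$B:=B_\omega(x,r)\cap U_\omega$ and $m:=\mu_\omega(B)$.

(i) One has $\diam(\widehat X,\omega)\le C_nI_X(1/2)$. If
$r\le\diam(\widehat X,\omega)$, then $r\le C_nI_X(m)$.

(ii) If $m\le1/2$, and $b>0$ satisfies
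$\mu_\omega(\varphi\le-b)\le\frac1{12n}$, then
$$r\le C_n\big(I_B(m)+\sqrt b\,m^{\frac1{2n}}\big).$$
\end{theorem}

For instance, if $p>n$ and $\|v\|_{L^p(\mu_\omega)}\le M$ for all
$v\in\mathcal P_\theta$, then (i) and Chebyshev's inequality give
$$\diam(\widehat X,\omega)\le C_n\,\frac{p}{p-n}\,\sqrt M .$$
This hypothesis is the one under which Guedj-Lu \cite{GL} bound Monge-Amp\`ere
potentials. Part (ii) is a local non-collapsing estimate of the kind studied in
\cite{GS}, \cite[Theorem 1.6]{Vu} and \cite{DNV}, since $I_B$ is controlled by
the density on $B$ alone (Lemma \ref{le-skoda}). It requires a bound for the
potential only outside a set of measure $\frac1{12n}$.

At the critical exponent $p=n$ the Nash entropy no longer controls the diameter,
by Theorem \ref{th-main}. The next result shows that it still controls the
spectral gap.

\begin{theorem}\label{th-sobolev}
Let $p\ge n$ and $p^*:=\frac{2np}{np-p+n}$. Let $\omega\in\mathcal S(X,A)$
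satisfy $\mu_\omega(f_\omega>e^t)\le Kt^{-p}$ for all $t>0$. Then every locally
Lipschitz function $u$ on $U_\omega$ with $|\nabla u|\in L^2(\mu_\omega)$ lies in
$L^{p^*}(\mu_\omega)$, and
$$\Big\|u-\int u\,d\mu_\omega\Big\|_{L^{p^*}(\mu_\omega)}\le C\,\|\nabla u\|_{L^2(\mu_\omega)},$$
where $C$ depends only on $X,\omega_X,A,p,K$. In particular, a bound on
$\int_Xf_\omega(\log^+f_\omega)^n\,d\nu$ yields a uniform Poincar\'e inequality
on $\mathcal S(X,A)$.
\end{theorem}

For $p>n$ and smooth metrics of bounded Nash entropy this is
\cite[Theorem 1.1]{ZZ2}. The case $p=n$ appears to be new, and there is no
uniform Poincar\'e inequality for $p<n$ (Example \ref{ex-poincare}). Finally, as
in \cite{Vu}, the estimates pass to singular spaces.

\begin{corollary}\label{cor-singular}
Let $(X',\omega_{X'})$ be a connected compact normal K\"ahler space of dimension
$n$, and let $\nu$ be the probability measure proportional to $\omega_{X'}^n$.
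Let $\mathcal S(X',A)$ be the set of closed positive $(1,1)$-currents $\omega$
with local potentials, possibly unbounded, which are K\"ahler forms on a
non-empty Zariski open set $U_\omega\subset X'_{\rm reg}$ and satisfy
$\int_{U_\omega}\omega\wedge\omega_{X'}^{n-1}\le A$. Then the implications
(i)$\Rightarrow$(ii)$\Rightarrow$(iii) of Theorem \ref{th-main}, as well as
Theorem \ref{th-lorentz}, Corollary \ref{cor-rates} and Theorem \ref{th-sobolev},
hold with $X'$ in place of $X$.
\end{corollary}

Let us describe the method. As in \cite{GPT,GPSS1,GT}, we solve an auxiliary
Monge-Amp\`ere equation and pass to the Laplacian of $\omega$ by the
arithmetic-geometric mean inequality. However, we use neither Green's functions
nor an $L^\infty$ estimate for the auxiliary solution. Instead we truncate the
solution, from below by a maximum and from above by an envelope, and check by
counting mass that most of its Monge-Amp\`ere measure survives (Lemma
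\ref{le-barrier}). The oscillation of the resulting function is then governed by
quantiles of quasi-psh functions rather than by a sup norm, and this is what
makes the final estimate sharp. A weighted integration by parts, similar in
spirit to the energy estimates of \cite[Section 2.3]{Vu}, turns this function
into an isocapacitary inequality. We conclude by Maz'ya's truncation method
\cite{Mazya}. The current $\omega$ is never regularized. For the converse
statements we use radial metrics, following \cite{GGZ,GS}.

\section{Isocapacitary inequalities}

We normalize $\dc$ so that $\ddc=\frac i{2\pi}\partial\bar\partial$, and the
Riemannian metric of a K\"ahler form $\omega$ so that
$$|\nabla u|^2\,\omega^n=n\,du\wedge\dc u\wedge\omega^{n-1}.$$
Other conventions multiply lengths by an absolute constant. The letter $C_n$
stands for constants depending only on $n$. In this section we fix
$\omega=\theta+\ddc\varphi\in\mathcal S(X)$ with $\varphi\in\mathcal P_\theta$,
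we write $U,V,\mu$ for $U_\omega,V_\omega,\mu_\omega$, and we put
$$\eps:=\frac1{12n}.$$

For a $\theta$-psh function $v$, let $\theta_v^n$ be the non-pluripolar
Monge-Amp\`ere measure of $\theta+\ddc v$. Non-pluripolar products on $X$ have
finite mass, do not charge pluripolar sets, and agree with the Bedford-Taylor
products on open sets where the potentials are locally bounded
\cite[Section 1]{BEGZ}. In particular $\theta_\varphi^n=V\mu$ and
$\int_U\omega_X\wedge\omega^{n-1}<\infty$. Since $V>0$, the class $\{\theta\}$ is
big \cite[Proposition 1.22]{BEGZ}. We shall use the following known facts, in
which $v,w$ are $\theta$-psh.

\begin{itemize}
\item[(P1)] \emph{Locality} \cite[Proposition 1.4]{BEGZ}. One has
$\one_{\{v>w\}}\theta^n_{\max\{v,w\}}=\one_{\{v>w\}}\theta_v^n$.

\item[(P2)] \emph{Monotonicity} \cite[Theorem 1.2]{WN}. If $v\le w+O(1)$, then
$\int_X\theta_v^n\le\int_X\theta_w^n$.

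\item[(P3)] \emph{Envelopes} \cite[Lemma 3.7]{DDL1}. Suppose that some
$\theta$-psh function lies below $\min\{v,w\}$, and let $P=P(v,w)$ be the largest
one. Then $\theta_P^n\le\one_{\{P=v\}}\theta_v^n+\one_{\{P=w\}}\theta_w^n$.

\item[(P4)] \emph{Solvability} (\cite[Remark 2.5, Theorem 3.12]{DDL1} and
\cite[Theorem 4.7]{DDL2}). The model potential $\phi=P_\theta[\varphi]$ is a
$\theta$-psh function with $\varphi\le\phi\le0$ and $\int_X\theta_\phi^n=V$.
Every positive measure of mass $V$ which does not charge pluripolar sets equals
$\theta_v^n$ for some $v\in\mathcal P_\theta$ with $v\le\phi+O(1)$.

\item[(P5)] \emph{Mixed inequality} (\cite{Kol}, \cite[Theorem 1.3]{Dinew}). Let
$\psi$ be a bounded $\omega$-psh function on $U$ and $g\ge0$ a bounded Borel
function. If $(\omega+\ddc\psi)^n\ge g\,\omega^n$ on $U$, then
$(\omega+\ddc\psi)\wedge\omega^{n-1}\ge g^{1/n}\omega^n$ on $U$.
\end{itemize}

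\subsection{Bounded barriers}

The next lemma produces an $\omega$-psh function with controlled oscillation
whose Laplacian is large on most of a given set.

\begin{lemma}\label{le-barrier}
Let $G\subset U$ be a Borel set with $m:=\mu(G)>0$, and let $a,b>0$ satisfy
\begin{equation}\label{eq-ab}
\Lambda_G(a)\le\eps m,\qquad \mu(\varphi\le-b)\le\eps .
\end{equation}
Then there are an $\omega$-psh function $\psi$ on $U$ and a Borel function $h$
with $0\le h\le\one_G$ such that
$$0\le\psi\le a+b,\qquad \int h\,d\mu\ge(1-2\eps)m,\qquad
(\omega+\ddc\psi)\wedge\omega^{n-1}\ge m^{-1/n}h\,\omega^n .$$
\end{lemma}

\begin{proof}
By (P4) there is $v\in\mathcal P_\theta$ with $v\le\phi+O(1)$ and
$V^{-1}\theta_v^n=m^{-1}\one_G\,\mu$. Put
$$v_1:=\max\{v,\varphi-a\},\qquad w:=P(v_1,\varphi+b).$$
The function $\varphi-a$ lies below both $v_1$ and $\varphi+b$, so $w$ is well
defined, and
$$\varphi-a\le w\le\varphi+b,\qquad \varphi-a\le v_1\le\phi+O(1),\qquad v_1\le0 .$$
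By (P2), both $V^{-1}\theta_{v_1}^n$ and $V^{-1}\theta_w^n$ are probability
measures.

Let $D:=\{v>\varphi-a\}$. Since $\varphi\le0$, the complement of $D$ lies in
$\{v\le-a\}$, whence $\mu(G\setminus D)\le\eps m$. By (P1),
$$V^{-1}\theta_{v_1}^n=m^{-1}\one_{G\cap D}\,\mu+\sigma_1,$$
where $\sigma_1$ is a positive measure. Its mass is
$1-m^{-1}\mu(G\cap D)\le\eps$.

Because $w\le v_1\le0$, the contact set $\{w=\varphi+b\}$ lies in
$\{\varphi\le-b\}$. Therefore (P3) gives
$$V^{-1}\theta_w^n\le m^{-1}\one_G\,\mu+\sigma,\qquad
\sigma:=\sigma_1+\one_{\{\varphi\le-b\}}\,\mu,$$
and $\sigma$ has mass at most $2\eps$. By the Radon-Nikodym theorem,
$V^{-1}\theta_w^n=k\,(m^{-1}\one_G\,\mu+\sigma)$ for a Borel function
$0\le k\le1$. Let $h:=k\one_G$. Comparing total masses, we find
$$1\le m^{-1}\int h\,d\mu+2\eps .$$
Finally set $\psi:=w-\varphi+a$ on $U$, where $\varphi$ is smooth. This function
is $\omega$-psh, takes values in $[0,a+b]$, and satisfies
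$(\omega+\ddc\psi)^n=\theta_w^n\ge m^{-1}h\,\omega^n$ on $U$. The last assertion
follows from (P5) and $h^{1/n}\ge h$.
\end{proof}

\subsection{Integration by parts}

We first recall the standard fact that $X\setminus U$ is negligible for the
Dirichlet energy.

\begin{lemma}\label{le-cutoff}
There are smooth functions $0\le\chi_k\le1$ with compact support in $U$ such that
$\chi_k\to1$ pointwise on $U$ and $\int|\nabla\chi_k|^2d\mu\to0$.
\end{lemma}

\begin{proof}
Choose an $\omega_X$-psh function $\rho\le0$ which is smooth on $U$ and equals
$-\infty$ on $X\setminus U$ (see \cite[Lemma 2.1]{DP}). Let
$\xi:(-\infty,0]\to[0,1]$ be smooth and convex, with $\xi=0$ on $(-\infty,-2]$,
$\xi(0)=1$ and $0\le\xi'\le1$. Then $\chi_k:=\xi(\rho/k)$ has compact support in
$U$, tends to $1$ on $U$, and satisfies $\ddc\chi_k\ge-\omega_X/k$. Stokes'
formula on $U$ gives
$$\int_Ud\chi_k\wedge\dc\chi_k\wedge\omega^{n-1}
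=-\int_U\chi_k\,\ddc\chi_k\wedge\omega^{n-1}
\le\frac1k\int_U\omega_X\wedge\omega^{n-1},$$
and the last integral is finite.
\end{proof}

\begin{lemma}\label{le-parts}
Let $L>0$ and let $\psi$ be an $\omega$-psh function on $U$ with
$0\le\psi\le L$. For every bounded locally Lipschitz function $u$ on $U$,
$$\frac1V\int_Uu^2(\omega+\ddc\psi)\wedge\omega^{n-1}
\le(1+\eps)\int u^2d\mu+\frac{4L}{n\eps}\int|\nabla u|^2d\mu .$$
\end{lemma}

\begin{proof}
Suppose first that $u$ is smooth with compact support in $U$. Put
$g:=1+\eps\psi/L$, so that $1\le g\le1+\eps$. As $\omega+\ddc\psi\ge0$, we have
\begin{align*}
\int_Uu^2(\omega+\ddc\psi)\wedge\omega^{n-1}
&\le\int_Uu^2g\,(\omega+\ddc\psi)\wedge\omega^{n-1}\\
&\le(1+\eps)\int_Uu^2\omega^n+\int_Uu^2g\,\ddc\psi\wedge\omega^{n-1}.
\end{align*}
Being bounded and quasi-psh, $\psi$ belongs to $W^{1,2}_{\rm loc}(U)$ and
satisfies $d(\psi\,\dc\psi)=d\psi\wedge\dc\psi+\psi\,\ddc\psi$. Since
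$\omega^{n-1}$ is smooth and closed on $U$, the last integral equals
$$-\frac\eps L\int_Uu^2\,d\psi\wedge\dc\psi\wedge\omega^{n-1}
-2\int_Uug\,du\wedge\dc\psi\wedge\omega^{n-1}.$$
Completing the square, we bound this by
$$\frac L\eps\int_Ug^2\,du\wedge\dc u\wedge\omega^{n-1}
\le\frac{4L}{n\eps}\int_U|\nabla u|^2\omega^n .$$
This proves the inequality for such $u$. It extends to compactly supported
Lipschitz functions by approximating them uniformly and in $W^{1,2}$.

In general we may assume $|\nabla u|\in L^2(\mu)$. We apply the inequality to
$\chi_ku$ and let $k\to\infty$. On the left we use Fatou's lemma. On the right we
use Lemma \ref{le-cutoff} together with
$\|\nabla(\chi_ku)\|_{L^2(\mu)}\le\|\nabla u\|_{L^2(\mu)}+\sup|u|\,\|\nabla\chi_k\|_{L^2(\mu)}$.
\end{proof}

\subsection{Energy between level sets}

Applying Lemma \ref{le-parts} to the function $\psi$ of Lemma \ref{le-barrier},
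with $L=a+b$, we obtain the isocapacitary inequality announced in the
introduction.

\begin{proposition}\label{pro-isocap}
Let $G\subset U$ be a Borel set with $m:=\mu(G)>0$, and let $a,b>0$ satisfy
\eqref{eq-ab}. If $u$ is a bounded locally Lipschitz function on $U$ with $u=1$
on $G$, then
$$(1-2\eps)\,m^{1-\frac1n}\le(1+\eps)\int u^2d\mu+\frac{4(a+b)}{n\eps}\int|\nabla u|^2d\mu .$$
\end{proposition}

We shall use it between consecutive level sets of a function. For $s>0$ let
$$\tau_E(s):=\inf\{t>0:\Lambda_E(t)\le s\}.$$
The functions $\Lambda_E$ and $\tau_E$ are non-increasing. Moreover $\tau_E(s)$
is finite, because $\mathcal P_\theta$ is bounded in $L^1(\nu)$ and $\mu$ is
absolutely continuous with respect to $\nu$.

\begin{proposition}\label{pro-levels}
Let $0<m\le1/2$, and let $u\ge0$ be a locally Lipschitz function on $U$ with
$\mu(u>0)\le m$. Let $E$ be a Borel set containing $\{u>0\}$, and let $b>0$
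satisfy $\mu(\varphi\le-b)\le\eps$. For $j\ge0$ put
$$m_j:=(1+\eps)^{-j}m,\qquad s_j:=\inf\{s\ge0:\mu(u>s)\le m_j\}.$$
Then $s_0=0$, the sequence $s_j$ increases to $\sup_Uu$, and
$\mu(u>s_j)\le m_j$. For $j\ge1$,
\begin{equation}\label{eq-levels}
(s_j-s_{j-1})^2\le C_n\big(\tau_E(\eps m_j)+b\big)\,m_j^{\frac1n-1}
\int_{\{s_{j-1}<u<s_j\}}|\nabla u|^2d\mu .
\end{equation}
If $E=X$, then \eqref{eq-levels} also holds with $b=0$.
\end{proposition}

\begin{proof}
The first assertions hold because $s\mapsto\mu(u>s)$ is right continuous, $u$ is
continuous, and $\mu$ charges every non-empty open subset of $U$.

To prove \eqref{eq-levels} we may assume $s_j>s_{j-1}$. Then $\mu(u>s)>m_j$ for
$0\le s<s_j$, so that $\mu(u\ge s_j)\ge m_j$. As $\mu$ has no atoms, there is a
Borel set $G\subset\{u\ge s_j\}\subset E$ with $\mu(G)=m_j$. Every
$a>\tau_E(\eps m_j)$ satisfies $\Lambda_G(a)\le\eps m_j$. The function
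$$u_j:=\min\Big\{1,\frac{(u-s_{j-1})^+}{s_j-s_{j-1}}\Big\}$$
equals $1$ on $G$, and since $m_j\le1/2$,
$$\int u_j^2\,d\mu\le m_{j-1}=(1+\eps)m_j\le(1+\eps)\,2^{-\frac1n}\,m_j^{1-\frac1n}.$$
We have $2^{-1/n}\le1-\frac1{2n}=1-6\eps$ and $(1+\eps)^2\le1+3\eps$, hence
$(1+\eps)^22^{-1/n}\le1-3\eps$. Thus, when Proposition \ref{pro-isocap} is
applied to $u_j$, the first term on the right can be absorbed. What remains is
$$\eps\,m_j^{1-\frac1n}\le\frac{4(a+b)}{n\eps}\int|\nabla u_j|^2d\mu
=\frac{4(a+b)}{n\eps\,(s_j-s_{j-1})^2}\int_{\{s_{j-1}<u<s_j\}}|\nabla u|^2d\mu .$$
Letting $a$ decrease to $\tau_E(\eps m_j)$ gives \eqref{eq-levels}.

Finally, every $b>\tau_X(\eps)$ is admissible, because
$\varphi\in\mathcal P_\theta$. Since $\tau_X(\eps)\le\tau_X(\eps m_j)$, the last
assertion follows after doubling $C_n$.
\end{proof}

\section{Proof of main results}

We begin with the estimates, and turn to their optimality afterwards. The index
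$\omega$ is again dropped from $U_\omega,\mu_\omega,f_\omega$ when no confusion
can arise.

\begin{proof}[Proof of Theorem \ref{th-dim}]
Let $u,m,E,b$ be as in Proposition \ref{pro-levels}, and assume in addition that
$|\nabla u|\le1$. The integral in \eqref{eq-levels} is then at most
$(1+\eps)m_j$. Taking square roots and summing over $j$, we get
$$\sup_Uu\le C_n\sum_{j\ge1}m_j^{\frac1{2n}}\sqrt{\tau_E(\eps m_j)}+C_n\sqrt b\,m^{\frac1{2n}} .$$
For $t>0$ let $J(t)$ be the set of $j\ge1$ with $t^2<\tau_E(\eps m_j)$. If
$j\in J(t)$, then $\Lambda_E(t^2)>\eps m_j$, and so
$m_j\le\eps^{-1}\min\{m,\Lambda_E(t^2)\}$. Since $(m_j)$ is a geometric sequence
whose ratio depends only on $n$,
$$\sum_{j\ge1}m_j^{\frac1{2n}}\sqrt{\tau_E(\eps m_j)}
=\int_0^\infty\sum_{j\in J(t)}m_j^{\frac1{2n}}\,dt\le C_nI_E(m).$$
We have proved that
\begin{equation}\label{eq-sup}
\sup_Uu\le C_n\big(I_E(m)+\sqrt b\,m^{\frac1{2n}}\big),\qquad \sup_Uu\le C_nI_X(m),
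\end{equation}
the second inequality being the case $E=X$, $b=0$.

Let $x_0\in U$ and $\rho:=d_\omega(x_0,\cdot)$. Let $s_*$ be a median of $\rho$,
that is, a number with $\mu(\rho>s_*)\le1/2$ and $\mu(\rho<s_*)\le1/2$. Applying
\eqref{eq-sup} to the positive and negative parts of $\rho-s_*$, we obtain
$|\rho-s_*|\le C_nI_X(1/2)$ on $U$. Since $\rho(x_0)=0$, it follows that
$\rho\le2C_nI_X(1/2)$. The point $x_0$ is arbitrary and $U$ is dense in
$\widehat X$, so the diameter bound follows.

Now let $x,r,B,m$ be as in the statement. The set $B$ is open and non-empty, so
$m>0$. The function $u:=(r-d_\omega(x,\cdot))^+$ on $U$ satisfies
$|\nabla u|\le1$, $\{u>0\}=B$ and $\sup_Uu=r$. If $m\le1/2$, then \eqref{eq-sup}
gives both (ii) and $r\le C_nI_X(m)$. If $m>1/2$ and
$r\le\diam(\widehat X,\omega)$, then $r\le C_nI_X(1/2)\le C_nI_X(m)$.
\end{proof}

The reference form $\omega_X$ and the density enter only through the next lemma.

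\begin{lemma}\label{le-skoda}
There are constants $C_0,S\ge1$, depending only on $(X,\omega_X)$, such that for
every $\omega\in\mathcal S(X,A)$ the form $\theta\in\{\omega\}$ can be chosen so
that
$$\Lambda_E(C_0At)\le\mu\big(E\cap\{f>e^t\}\big)+Se^{-t}$$
for all $t>0$ and all Borel sets $E$.
\end{lemma}

\begin{proof}
Let $\theta$ be the $\omega_X$-harmonic representative of $\{\omega\}$. Its
coordinates in a fixed basis of harmonic forms are obtained by pairing $\omega$
with fixed smooth closed forms, so they are bounded by a constant times the mass
of $\omega$. Hence $\theta\le C_1A\,\omega_X$ with $C_1=C_1(X,\omega_X)\ge1$, and
$v/(C_1A)\in\mathcal P_{\omega_X}$ for every $v\in\mathcal P_\theta$. By
\cite[Proposition 2.1]{Tian} there are $0<\alpha\le1$ and $S\ge1$ such that
\begin{equation}\label{eq-skoda}
\int_Xe^{-\alpha w}d\nu\le S\qquad\text{for all }w\in\mathcal P_{\omega_X}.
\end{equation}
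With $C_0:=2C_1/\alpha$ we get $\nu(v\le-C_0At)\le Se^{-2t}$ for
$v\in\mathcal P_\theta$. It remains to note that $\mu\le e^t\nu$ on
$\{f\le e^t\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-lorentz}]
By Lemma \ref{le-skoda} and a change of variable,
$$I_X(m)\le\sqrt{C_0A}\int_0^\infty\Big(\min\{m,\mu(f>e^{t^2})\}^{\frac1{2n}}
+\min\{m,Se^{-t^2}\}^{\frac1{2n}}\Big)\,dt .$$
Put $t_*:=\sqrt{\log(S/m)}$. For $t\ge t_*$ we have
$Se^{-t^2}\le me^{-(t-t_*)^2}$, and therefore
\begin{equation}\label{eq-gauss}
\int_0^\infty\min\{m,Se^{-t^2}\}^{\frac1{2n}}dt
\le m^{\frac1{2n}}\big(\sqrt{\log(S/m)}+C_n\big).
\end{equation}
Thus $I_X(m)\le C\sqrt A\,\mathcal R_\omega(m)$ for $0<m\le1$. We conclude by
Theorem \ref{th-dim}(i) and the inequality $I_X(1/2)\le I_X(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-rates}]
Let $m:=\mu(B_\omega(x,r))$. If $r>\diam(\widehat X,\omega)$, then $m=1$ and
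there is nothing to prove. Otherwise $r\le C\mathcal R_\omega(m)$ by Theorem
\ref{th-lorentz}.

In case (i), since $p>n$, we have
$\int_0^\infty\min\{m,Kt^{-2p}\}^{\frac1{2n}}dt=Cm^{\frac1{2n}-\frac1{2p}}$.
Moreover $\sqrt{\log(e/m)}\le Cm^{-\frac1{2p}}$. Hence
$r\le Cm^{\frac{p-n}{2np}}$, as required.

In case (ii), Chebyshev's inequality gives $\mu(f>e^t)\le K^pe^{-(p-1)t}$. By the
computation \eqref{eq-gauss} we obtain
\begin{equation}\label{eq-mlog}
r^{2n}\le Cm\log^n(e/m).
\end{equation}
The right-hand side is at most $C\sqrt m$, so $\log(e/m)\le C|\log r|$. Inserting
this into \eqref{eq-mlog} yields the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-sobolev}]
By Lemma \ref{le-skoda} we have $\Lambda_X(t)\le Ct^{-p}$, hence
$\tau_X(s)\le Cs^{-1/p}$. Note that $2/p^*=1-1/n+1/p$ and that $p^*\ge2$.

Assume first that $u\ge0$ and $\mu(u>0)\le1/2$. We use Proposition
\ref{pro-levels} with $m=1/2$, $E=X$ and $b=0$. The sets $\{s_{j-1}<u<s_j\}$ are
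disjoint, so the numbers $x_j:=m_j^{1/p^*}(s_j-s_{j-1})$ satisfy
$$\sum_{j\ge1}x_j^2\le C\int|\nabla u|^2d\mu .$$
Since $m_j^{1/p^*}s_j=\sum_{i=1}^j(1+\eps)^{-(j-i)/p^*}x_i$, Young's convolution
inequality shows that $\sum_jm_j^{2/p^*}s_j^2\le C\sum_jx_j^2$. Splitting
$\{u>0\}$ into the sets $\{s_{j-1}<u\le s_j\}$, up to a null set, we get
$$\int u^{p^*}d\mu\le\sum_{j\ge1}m_{j-1}s_j^{p^*}
\le(1+\eps)\Big(\sum_{j\ge1}m_j^{2/p^*}s_j^2\Big)^{p^*/2}
\le C\|\nabla u\|_{L^2(\mu)}^{p^*}.$$

For general $u$, let $s_*$ be a median of $u$, and apply this estimate to the
positive and negative parts of $u-s_*$. We find
$\|u-s_*\|_{L^{p^*}(\mu)}\le C\|\nabla u\|_{L^2(\mu)}$. Replacing $s_*$ by the
mean of $u$ at most doubles the left-hand side.
\end{proof}

We next construct the metrics which show that these estimates are optimal. Fix a
point $o\in X$ and coordinates $z$ centered at $o$ in which
$\omega_X=\ddc(|z|^2+\rho)$ with $\rho=O(|z|^3)$. Let $\chi$ be a cut-off
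function equal to $1$ near $0$. The form
$\omega_0:=\omega_X-\ddc(\chi(z/\delta)\rho)$ differs from $\omega_X$ by
$O(\delta)$, so it is K\"ahler for a small $\delta>0$, which we fix. Put
$t:=\log|z|^2$. Then $\omega_0=\ddc|z|^2$ near the closure of a coordinate ball
$\B=\{t<t_0+1\}$, for some $t_0<0$. Set $V_0:=\int_X\omega_X^n$ and
$F:=\sup_Xf_{\omega_0}\ge1$.

Let $g$ be a smooth positive function on $(-\infty,t_0+1)$ which equals $1$ near
both ends and satisfies $\int(g-1)e^{nt}dt=0$. Define
$$M(t):=\int_{-\infty}^tg(s)\,ne^{ns}ds,\qquad y:=M^{1/n},\qquad\text{so that}\quad
y'=\frac{M'}{nM^{1-1/n}}>0 .$$
Near both ends $y=e^t$. Hence the function $\int_{t_0+1}^t(y(s)-e^s)\,ds$ is
constant near $o$ and vanishes near $\partial\B$. Extending it by zero and adding
its $\ddc$ to $\omega_0$, we obtain a smooth K\"ahler form
$\omega_g\in\{\omega_X\}$ with
$$\omega_g=y\,\ddc t+y'\,dt\wedge\dc t\qquad\text{on }\B\setminus\{o\}.$$
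Since $(\ddc t)^n=0$ there, one computes
\begin{equation}\label{eq-radial}
\omega_g^n=g\,\omega_0^n,\qquad \int_{\{t<s\}}\omega_g^n=M(s),\qquad
|\nabla t|^2=\frac1{y'} .
\end{equation}
In particular $f_{\omega_g}\le Fg$, where $g:=1$ outside $\B$. Put
$\ell(s):=\int_{-\infty}^s\sqrt{y'}\,dt$. By \eqref{eq-radial}, $\ell(t)$ has
unit gradient on $\B\setminus\{o\}$. Therefore, for $s\le t_0$,
\begin{equation}\label{eq-ball}
B_{\omega_g}(o,\ell(s))\subset\{t<s\},\qquad \diam(X,\omega_g)\ge\ell(s).
\end{equation}

We shall prescribe $g$ only on $(-\infty,t_0]$, equal to $1$ near both ends of
this interval and subject to
\begin{equation}\label{eq-small}
\Big|\int_{-\infty}^{t_0}(g-1)\,ne^{nt}dt\Big|\le c_* .
\end{equation}
On $(t_0,t_0+1)$ we then let $g-1$ be the multiple of a fixed bump function for
which $\int(g-1)e^{nt}dt=0$. The constant $c_*\in(0,1]$ is fixed so small that
$1/2\le g\le2$ on that interval.

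\begin{lemma}\label{le-model}
There are constants $j_0\in\mathbb N$ and $C>0$, depending only on
$(X,\omega_X)$, with the following property. For every finitely supported
sequence $(c_j)_{j\ge j_0}$ of non-negative numbers with $\sum_jc_j\le c_*$,
there is a smooth K\"ahler form $\omega\in\{\omega_X\}$ such that, for every
weight $\Phi$,
$$\mathcal N_\Phi(\omega)\le\Phi(C)+C\sum_jc_j\Phi(2^j),\qquad
\diam(X,\omega)\ge C^{-1}\sum_j2^{j/2}c_j^{\frac1{2n}}-C .$$
\end{lemma}

\begin{proof}
Put $a_j:=2^j/(4n)$ and $J_j:=(-2a_j,-a_j)$. These intervals are disjoint. Choose
$j_0$ so that $a_{j_0}\ge\max\{2,-t_0\}$ and $2^{j_0-1}\ge\log(2F)$. Fix a smooth
function $0\le\beta\le2$ with compact support in $(1,2)$ and integral $1$. On
$(-\infty,t_0]$ let
$$g:=1+\sum_jg_j,\qquad ne^{nt}g_j(t):=\frac{c_j}{a_j}\,\beta(-t/a_j).$$
Then $\int g_j\,ne^{nt}dt=c_j$, so \eqref{eq-small} holds. We take
$\omega:=\omega_g$.

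The region where $g\le2$ contributes at most $\Phi(\log(2F))$ to
$\mathcal N_\Phi(\omega)$. At a point where $g>2$, we have $t\in J_j$ for some
$j$, and $g\le2g_j\le2e^{2na_j}$. There $\log f_\omega\le\log(2F)+2^{j-1}\le2^j$.
Moreover $\mu_\omega(g>2,\ t\in J_j)\le2c_j/V_0$. The bound on
$\mathcal N_\Phi(\omega)$ follows.

To estimate the diameter, put $b_j:=2^{j/2}c_j^{1/(2n)}$. Call $j$ \emph{good} if
$c_j>0$ and $2^{i/2}c_i\le2^{j/2}c_j$ for all $i\ge j$. Given $j$ with $c_j>0$,
an index $i\ge j$ which maximizes $2^{i/2}c_i$ is good, and
$$b_j\le2^{-\frac{i-j}2}\,2^{\frac{i-j}{4n}}\,b_i\le2^{-\frac{i-j}4}b_i .$$
Consequently $\sum_jb_j\le C\sum_{j\text{ good}}b_j$. The indices with
$c_j<e^{-na_j}$ contribute at most $\sum_j2^{j/2}e^{-a_j/2}\le C$ to the last
sum. If $j$ is good and $c_j\ge e^{-na_j}$, then on $J_j$ we have
$$M\le e^{-na_j}+\sum_{i\ge j}c_i\le5c_j,\qquad\text{hence}\qquad
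y'\ge\frac{c_j^{1/n}}{5na_j}\,\beta(-t/a_j).$$
For such $j$ we get $\int_{J_j}\sqrt{y'}\,dt\ge C^{-1}b_j$. Summing over these
indices and using \eqref{eq-ball} with $s=t_0$, we obtain the lower bound for the
diameter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
Put $\gamma_j:=\big(2^{jn}/\Phi(2^j)\big)^{\frac1{2n-1}}$ for $j\ge0$. As $\Phi$
is monotone, \eqref{eq-criterion} is equivalent to $\sum_j\gamma_j<\infty$. For
any numbers $c_j\ge0$ we have
\begin{equation}\label{eq-holder}
2^{j/2}c_j^{\frac1{2n}}=\big(c_j\Phi(2^j)\big)^{\frac1{2n}}\,\gamma_j^{1-\frac1{2n}} .
\end{equation}

(i)$\Rightarrow$(ii). Let $\omega\in\mathcal V(X,A,\Phi,K)$ and
$c_j:=\mu(2^j<\log f\le2^{j+1})$. Then $\sum_jc_j\Phi(2^j)\le K$. For an integer
$k\ge0$, the subadditivity of $s\mapsto s^{1/(2n)}$, the identity
\eqref{eq-holder} and H\"older's inequality give
\begin{align*}
\int_{2^{k/2}}^\infty\mu(f>e^{t^2})^{\frac1{2n}}dt
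&\le\sum_{i\ge k}2^{i/2}\sum_{j\ge i}c_j^{\frac1{2n}}
\le4\sum_{j\ge k}2^{j/2}c_j^{\frac1{2n}}\\
&\le4K^{\frac1{2n}}\Big(\sum_{j\ge k}\gamma_j\Big)^{1-\frac1{2n}}=:\delta_k .
\end{align*}
The numbers $\delta_k$ are finite, do not depend on $\omega$, and tend to $0$.
Therefore
$$\mathcal R_\omega(m)\le\mathcal R(m):=m^{\frac1{2n}}\sqrt{\log(e/m)}
+\inf_{k\ge0}\big(2^{k/2}m^{\frac1{2n}}+\delta_k\big),$$
where $\mathcal R(1)<\infty$ and $\mathcal R(m)\to0$ as $m\to0$. Theorem
\ref{th-lorentz} now bounds the diameter. It also shows that
$m=\mu(B_\omega(x,r))$ either equals $1$ or satisfies
$r\le C\sqrt A\,\mathcal R(m)$. In both cases $m$ is bounded below by a positive
number $\kappa(r)$ independent of $\omega$ and $x$.

(ii)$\Rightarrow$(iii). A $2r$-separated subset of $\widehat X$ has at most
$1/\kappa(r)$ points. Thus the complete spaces $(\widehat X,\omega)$ are
uniformly totally bounded and have uniformly bounded diameter. They are therefore
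compact, and Gromov's precompactness criterion applies.

(iii)$\Rightarrow$(iv). The diameter is continuous in the Gromov-Hausdorff
topology.

(iv)$\Rightarrow$(i). Suppose that (i) fails, so that
$\Gamma_N:=\sum_{j=j_0}^N\gamma_j\to\infty$. For $j_0\le j\le N$ put
$c_j:=c_*\gamma_j/(\Gamma_N\Phi(2^j))$, and put $c_j:=0$ for $j>N$. By
\eqref{eq-holder},
$$\sum_jc_j\le\sum_jc_j\Phi(2^j)=c_*,\qquad
\sum_j2^{j/2}c_j^{\frac1{2n}}=c_*^{\frac1{2n}}\,\Gamma_N^{1-\frac1{2n}} .$$
Lemma \ref{le-model} provides smooth K\"ahler forms $\omega_N\in\{\omega_X\}$
with $\mathcal N_\Phi(\omega_N)\le\Phi(C)+Cc_*$ and
$\diam(X,\omega_N)\to\infty$. Hence (iv) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-singular}]
Let $\pi:Y\to X'$ be a resolution which is an isomorphism over $X'_{\rm reg}$ and
such that $Y$ carries a K\"ahler form $\omega_Y$ (see \cite[Lemma 2.2]{CMM}). The
form $\eta:=\pi^*\omega_{X'}$ is semi-positive with $\int_Y\eta^n>0$. By
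\cite{DP} there are $\delta>0$ and a quasi-psh function $\rho$, equal to
$-\infty$ on an analytic set and smooth outside it, such that
$\eta+\ddc\rho\ge\delta\omega_Y$. A regularized maximum $\rho_k$ of $\rho$ and
$-k$ is smooth and $\eta$-psh, and equals $\rho$ on $\{\rho>1-k\}$.

Given $\omega\in\mathcal S(X',A)$, put
$T:=\one_{\pi^{-1}(U_\omega)}\pi^*\omega$. This current is closed by the
Skoda-El Mir theorem, so $T\in\mathcal S(Y)$. It defines the same metric measure
space as $\omega$. We have
$$A\ge\int_YT\wedge\eta^{n-1}=\int_YT\wedge(\eta+\ddc\rho_k)^{n-1}
\ge\delta^{n-1}\int_{\{\rho>1-k\}}T\wedge\omega_Y^{n-1}.$$
As $T$ has integrable coefficients, letting $k\to\infty$ shows that
$T\in\mathcal S(Y,\delta^{1-n}A)$. Furthermore $\eta^n\le C\omega_Y^n$, so
\eqref{eq-skoda} holds on $(Y,\omega_Y)$ for the probability measure proportional
to $\eta^n$. Hence Lemma \ref{le-skoda} holds for $T$, with the density taken
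with respect to this measure. All the statements in question were deduced from
that lemma, Theorem \ref{th-dim} and Proposition \ref{pro-levels}, and the last
two apply to $T$.
\end{proof}

We close with the two examples mentioned in the introduction.

\begin{example}\label{ex-log}
\emph{The rate in Corollary \ref{cor-rates}(ii) is optimal.} For large $a$,
choose a smooth function $0<g\le1$ on $(-\infty,t_0]$ which equals $1$ outside
$(-2a-1,-a+1)$ and satisfies
$$g(t)=a^{-1}e^{-n(t+2a)}\qquad\text{for }-2a\le t\le-a .$$
The left-hand side of \eqref{eq-small} is at most $e^{n(1-a)}$. So
$\omega:=\omega_g$ is defined, and $f_\omega\le2F$. On $[-2a,-a]$ we have
$$M'=\frac na\,e^{-2na},\qquad M\le(n+1)e^{-2na},\qquad y'\ge\frac{e^{-2a}}{(n+1)a}.$$
Hence $\ell(-a)\ge r:=e^{-a}\sqrt{a/(n+1)}$. Since $|\log r|\le a$ for large $a$,
it follows from \eqref{eq-radial} and \eqref{eq-ball} that
$$\mu_\omega(B_\omega(o,r))\le\frac{(n+1)e^{-2na}}{V_0}
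\le\frac{(n+1)^{n+1}}{V_0}\,\frac{r^{2n}}{|\log r|^n},$$
and $r\to0$ as $a\to\infty$. In particular the Euclidean lower bound $cr^{2n}$,
whose validity is discussed in \cite[Section 1.1]{ZZ1}, does not follow even from
an $L^\infty$ bound on the density.
\end{example}

\begin{example}\label{ex-poincare}
\emph{There is no uniform Poincar\'e inequality for $0<p<n$.} For large $j$, let
$\omega$ be the metric constructed in the proof of Lemma \ref{le-model} from the
sequence whose only non-zero term is $c_j=2^{-jp}$. For $\Phi(t)=(1+t)^p$, the
quantity $\mathcal N_\Phi(\omega)$ is bounded independently of $j$. Moreover
$M\le2c_j$ on $(-\infty,-a_j]$. Let $u$ be the Lipschitz function which equals
$1$ on $\{t\le-2a_j\}$, equals $-1-t/a_j$ where $t\in J_j$, and vanishes
elsewhere. By \eqref{eq-radial},
$$\int_X|\nabla u|^2\omega^n=\frac n{a_j^2}\int_{J_j}M^{1-\frac1n}dt\le C2^{-j}c_j^{1-\frac1n},
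\qquad\int_Xu^2\omega^n\ge c_j\int_1^2(s-1)^2\beta(s)\,ds .$$
For large $j$ we have $\mu_\omega(u>0)\le1/2$, so the variance of $u$ is at least
$\frac12\int u^2d\mu_\omega$. The first non-zero eigenvalue of the Laplacian of
$\omega$ is therefore at most $C2^{-j}c_j^{-1/n}=C2^{-j(1-p/n)}$, which tends to
$0$.
\end{example}

\end{document}
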